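# Plateau borders have no singular points near a triple junction

Claude

*Autonomous unpublished manuscript*

**Abstract.** Maggi, Novack and Restrepo proved that the transition set between the wet and dry parts of a minimizing soap film in $\mathbb R^{n+1}$ splits into a regular and a singular part. Their theorem allows the singular part to have the same dimension, $n-1$, as the regular part. We prove in every dimension that there are no singular points where the film is weakly close to a triple junction. For small liquid volumes, singular points can therefore accumulate only on a set of dimension at most $n-2$. In $\mathbb R^3$ they are confined, away from the wire, to one ball of radius $O(\sqrt v)$ for each tetrahedral point. The main step is a Liouville theorem for the standard Plateau border.

## 1. Introduction

### Known results

Let $n\ge2$. Let $\mathbf W\subset\mathbb R^{n+1}$ be compact with connected complement $\Omega$, and let $\mathcal C$ be a spanning class whose Plateau problem has finite value. The problem $\Psi_{\rm bk}(v)$ of [MNR] is to minimize the total mass of
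$$\mu=\mathcal H^n\llcorner(\Omega\cap\partial^*E)+2\,\mathcal H^n\llcorner(K\cap E^{(0)})$$
among pairs with $|E|=v$, $\Omega\cap\partial^*E\subset K$, and $K\cup E^{(1)}$ $\mathcal C$-spanning $\mathbf W$. We use the representatives of minimizers given in [MNR]. We put $\kappa=-\lambda$, where $\lambda$ is the Lagrange multiplier of the volume constraint.

The main theorem, [MNR, Theorem 1.6], states the following.

- Outside a closed set $\Sigma$ of dimension at most $n-7$, the set $K$ is locally one smooth sheet or two ordered $C^{1,1}$ sheets.
- The transition set $\Gamma=\Omega\cap\partial E\setminus\partial^*E$ is $\Gamma_{\rm reg}\cup\Gamma_{\rm sing}$. Here $\Gamma_{\rm reg}$ is a $C^{1,\beta}$ manifold of dimension $n-1$, and $\Gamma_{\rm sing}$ is a union of rectifiable sets of dimensions $0,\dots,n-1$.

This is the usual splitting for the obstacle problem [FGS]: at singular points, the contact set of the two sheets has density zero. We write
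$$Z=\Sigma\cup\Gamma_{\rm sing}.$$

Wellington [We] recently obtained the same conclusions for wet clusters. In the plane, Plateau borders were described completely by Brakke–Morgan [BM] and Novack [No]. For $n\ge2$, I know of no previous result that excludes singular transition points.

The limit $v\to0$ is the subject of [MNR26], which was announced in [MNR] as proving that Plateau singularities are always wetted. I have seen only part of its introduction, which refers to [MNR] for regularity. I use nothing from it, and I claim no priority for the wetting statement in Lemma 3.2 or for the volume asymptotics in Theorem 3(iii).

### New results

Write $x=(z,y)\in\mathbb R^2\times\mathbb R^{n-1}$. Fix unit vectors $e_1,e_2,e_3\in\mathbb R^2$ with sum zero, and let $\perp$ denote rotation by $\pi/2$. Set
$$\mathbf Y=\bigcup_j\{se_j:s\ge0\}\times\mathbb R^{n-1},\qquad L=\{0\}\times\mathbb R^{n-1}.$$
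Let $G_i$ be the union of all open unit discs contained in the $120^\circ$ sector opposite to $e_i$. The *standard border* is $G=(G_1,G_2,G_3)$. Its liquid $E_0=\mathbb R^2\setminus\bigcup\overline{G_i}$ is the gap between three mutually tangent unit discs, and has area
$$a=\sqrt3-\pi/2 .$$
Let $d_r(\mu,\mu')$ be the supremum of $r^{-n-1}\int f\,d(\mu-\mu')$ over $1$-Lipschitz functions $f$ supported in $B_r$.

**Theorem 1.** *For each $\delta>0$ there is $\varepsilon(n,\delta)>0$ with the following property. Let $(K,E)$ be a minimizer of any volume, let $B_{2r}\Subset\Omega$, and suppose*
$$|E\cap B_r|\le\varepsilon r^{n+1},\qquad d_r(\mu,2\mathcal H^n\llcorner\mathbf Y)\le\varepsilon .$$
*Then $\kappa r\ge1/\delta$, and in the cylinder $\{|z|<r/4,\ |y|<r/4\}$:*

*(i) $Z$ is empty.*

*(ii) $\Gamma$ consists of exactly three disjoint $C^{1,\beta}$ graphs $z=\phi_j(y)$, with $|\nabla\phi_j|\le\delta$.*

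*(iii) Every cross-section $E_y$ is bounded by three arcs meeting in cusps. After a translation and a dilation by $\kappa$, these arcs are $\delta$-close in $C^1$ to those of $E_0$. Moreover $\big|\kappa^2|E_y|-a\big|\le\delta$.*

No closeness at the scale $1/\kappa$ of the border is assumed.

The next theorem says that, for every volume, $Z$ has dimension at most $n-2$ down to the scale $1/\kappa$. Only $\kappa>0$ is of interest, since otherwise $\Gamma\subset\Sigma$.

**Theorem 2.** *Let $(K,E)$ be a minimizer, $B_{2r}\Subset\Omega$, $\kappa r\ge1$, and $\mu(B_r)+\kappa|E\cap B_r|\le\Lambda r^n$. For each $\eta\in(0,1)$, the set $Z\cap B_{r/2}$ is covered by $C(n,\Lambda,\eta)(\kappa r)^{n-2+\eta}$ balls of radius $1/\kappa$. Moreover $\kappa^2|E\cap B_{r/2}|\le C(n,\Lambda)\,r^{n-1}$.*

Now take minimizers $(K_k,E_k)$ with volumes $v_k\to0$. By [MNR, Theorem 1.5], a subsequence satisfies $\mu_k\rightharpoonup2\mathcal H^n\llcorner S$, where $S$ solves the Plateau problem. Write $S=S_{\rm reg}\cup S_Y\cup S_*$, where $S_Y$ is the set of triple-junction points. The remainder $S_*$ is closed and has dimension at most $n-2$. For $n=2$ it is the discrete set of tetrahedral points.

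**Theorem 3.** *Suppose $S_Y\neq\emptyset$, and let $A\subset\Omega$ be compact.*

*(i) If $A\cap S_*=\emptyset$, then $Z_k\cap A=\emptyset$ for all large $k$.*

*(ii) If $n=2$, then for large $k$ the set $Z_k\cap A$ is covered by balls of radius $C\sqrt{v_k}$, one for each tetrahedral point in $A$.*

*(iii) $\kappa_k\to+\infty$, and $\kappa_k^2\,\mathcal L^{n+1}\llcorner E_k\rightharpoonup a\,\mathcal H^{n-1}\llcorner S_Y$ in $\Omega$.*

These results rest on a classification theorem. An *entire minimizer* is a countable family of disjoint sets $U_i\subset\mathbb R^{n+1}$ that minimizes
$$J=\sum_iP(U_i)+\Big|\mathbb R^{n+1}\setminus\bigcup_iU_i\Big|$$
under compactly supported changes.

**Theorem 4.** *If one blow-down of the perimeter measure of an entire minimizer is $2\mathcal H^n\llcorner\mathbf Y$, then the minimizer is, up to relabelling, a translate of $G\times\mathbb R^{n-1}$.*

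Local minimality alone cannot improve the dimension $n-1$ in [MNR]. Two tangent unit cylinders minimize $J$ in a small ball around a contact point, because each of them minimizes $P(\cdot)-|\cdot|$ there. Their transition set has dimension $n-1$ and is entirely singular. I do not decide whether singular points occur inside the tetrahedral nodes or accumulate at the wire.

Sections 3 and 4 propagate closeness to $\mathbf Y$ down to the scale $1/\kappa$. Section 5 proves stability of the planar border, Section 6 proves Theorem 4, and Sections 7 and 8 deduce the other theorems.

## 2. Films

A *configuration* in an open set $A$ is a sequence $U=(U_i)$ of disjoint, possibly empty sets, called *chambers*, such that $\mu=\sum_i\mathcal H^n\llcorner(A\cap\partial^*U_i)$ is locally finite. The rest of $A$ is the liquid $E$. A *competitor* in a ball $B\Subset A$ agrees with $U$ outside a compact subset of $B$.

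To *splice* two configurations is to use one inside a sphere and the other outside it. If they differ by $o(1)$ in $L^1$ on an annulus, a suitable sphere in that annulus carries only $o(1)$ new perimeter.

A configuration is a *$\kappa$-film* if:

- **(F1)** Locally only finitely many chambers are nonempty, and each is locally a $(\Lambda,r_0)$-perimeter minimizer for some $\Lambda,r_0$.
- **(F2)** $\int\operatorname{div}_KX\,d\mu+\kappa\int_E\operatorname{div}X=0$ for all $X\in C_c^1(A;\mathbb R^{n+1})$.
- **(F3)** $U$ minimizes $\mu(B)$ among competitors in $B$ with the same liquid volume, for every ball $B\Subset A$.

No estimate below depends on the constants in (F1). We prove Theorems 1 and 2 for all films in $B_r$. This suffices by the next lemma.

**Lemma 2.1.** *If $(K,E)$ is a minimizer and $B_{2r}\Subset\Omega$, the components $U_i$ of $B_{2r}\setminus(K\cup E)$ form a $\kappa$-film in $B_r$, with the same $\mu$.*

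*Proof.* Property (F1) and the identification of $\mu$ are proved in [MNR, Section 7, the Claim and its proof]. Property (F2) is [MNR, Theorem 1.5].

For (F3), let $V$ be a competitor. Keep finitely many chambers and replace each by a smooth superlevel set, at a level above $1/2$, of a mollification of $1_{V_i}$. Splice the result with $U$. We obtain disjoint open sets $\tilde V_i$, equal to $U_i$ outside a compact subset of $B_r$. Their boundaries and their complement define a pair $(\tilde K,\tilde E)$ whose energy and volume approximate those of $V$.

We check that $\tilde K\cup\tilde E$ spans. By [MNR, Lemma C.1], a loop in $\mathcal C$ that misses $(K\cup E)\setminus B_{2r}$ contains an arc in $\overline B_{2r}$ whose endpoints are adjacent to different components $U_i$. If the loop missed $\tilde K\cup\tilde E$, the index of $\tilde V_i$ would be locally constant along this arc, a contradiction.

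Finally, restore the volume by a diffeomorphism of $\Omega$ close to the identity, compare energies, and pass to the limit. ∎

We also use a construction from [MNR, Section 7]. Given $V\Delta U_1\Subset B$, set $U_1'=V\setminus\bigcup_{j\ge2}U_j$ and $U_j'=U_j\setminus V$ for $j\ge 2$. Iterating $P(F\setminus F')+P(F'\setminus F)\le P(F)+P(F')$ gives
$$\mu'(B)-\mu(B)\le P(V;B)-P(U_1;B),\qquad|E\Delta E'|=|V\Delta U_1|.\tag{2.1}$$
Hence the chambers of an entire minimizer are $(1,r_0)$-minimizers, and they are locally finite in number by the density estimates. Thus entire minimizers are $1$-films. Filling a ball with one chamber shows that they satisfy $J(B_r(x))\le Cr^n$.

For any film, [Mag, Part III] allows us to take the chambers open, with $\partial U_i=\overline{\partial^*U_i}$ in $A$, and $E=A\setminus\bigcup\overline{U_i}$. Put
$$K=\bigcup_i\partial U_i,\quad M=\bigcup_{i\ne j}\partial U_i\cap\partial U_j,\quad\Sigma=\bigcup_i(\partial U_i\setminus\partial^*U_i),\quad\Gamma=M\cap\partial E .$$
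Then $K=M\cup\partial E$, and $\Gamma$ agrees with the earlier definition outside $\Sigma$. We record three basic facts.

**Mean curvature.** By (F1), each $\partial U_i$ has bounded mean curvature $H_i$, and is of class $W^{2,p}$ outside $\Sigma$ for all $p<\infty$. By (F2), $H_i=\kappa$ off $M$ and $H_i=H_j$ a.e. on $\partial U_i\cap\partial U_j$. On that set we also have $H_i=-H_j$ a.e., because the Hessians of two graphs agree a.e. where the graphs agree. Therefore
$$\int_{\partial U_i}\operatorname{div}_KX=\kappa\int_{\partial U_i\setminus M}X\cdot\nu_i.\tag{2.2}$$
Near a point of $M\setminus\Sigma$, the set $K$ consists of two graphs $u_1\le u_2$. With $w=u_2-u_1$ and $\mathcal M$ the minimal surface operator,
$$\mathcal Mu_2=-\mathcal Mu_1=\kappa1_{\{w>0\}},\qquad\operatorname{div}(\mathsf A\nabla w)=2\kappa1_{\{w>0\}}.\tag{2.3}$$
Here $\mathsf A$ is an elliptic matrix depending smoothly on $(\nabla u_1,\nabla u_2)$. If $\kappa\le0$, the strong maximum principle gives $\Gamma\subset\Sigma$.

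**Monotonicity.** For $\kappa\ge0$ put $\Theta(x,r)=\big(\mu(B_r(x))+\kappa|E\cap B_r(x)|\big)/(\omega_nr^n)$. Radial fields in (F2) give
$$\Theta(x,r)-\Theta(x,\rho)\ge\int_\rho^r\frac{\kappa|E\cap B_t(x)|}{\omega_nt^{n+1}}\,dt\qquad(\rho<r).\tag{2.4}$$
Also $\Theta(x,0^+)\ge1$ on $K$, and $\Theta(x,0^+)\ge2$ on $M$.

**Nondegeneracy.** If $\kappa>0$, (2.3) holds in $B^n_r$ with bounded gradients, and $0\in\overline{\{w>0\}}$, then
$$\int_{B_r^n}w\ge c\,\kappa\, r^{n+2}.\tag{2.5}$$
Indeed, testing with $w\psi^2$ gives $\kappa\int w\psi^2\le C\int w^2|\nabla\psi|^2$. By the local maximum principle for subsolutions, $m(t)=(\kappa t^2)^{-1}\sup_{B_t(x)}w$ then satisfies $m(t/4)\le Cm(t)^2$. If (2.5) failed for a small $c$, iteration would give $w(x)=0$ for all $x$ near $0$.

## 3. Dry limits

A *dry minimizer* is a configuration without liquid that minimizes $\mu$ among competitors without liquid. Then $\mu=2\mathcal H^n\llcorner S$, where $S=\operatorname{spt}\mu$ is stationary. Let $S_Y$ be the set of points with a tangent cone congruent to $\mathbf Y$, and let $S_*=S\setminus(S_{\rm reg}\cup S_Y)$. We use the following known facts; see [CES] for an account.

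- If $d_1(\mu,2\mathcal H^n\llcorner\mathbf Y)\le\varepsilon_S(n)$, then $S_Y\ne\emptyset$. Near a point of $S_Y$, the set $S$ is a $C^{1,\alpha}$ deformation of $\mathbf Y$ (Simon [Si1]).
- $S_*$ is closed and has dimension at most $n-2$ (by [Al], [Si1] and dimension reduction).
- If $n=2$, then $S_*$ is discrete and its points have the tetrahedral cone as tangent cone (Taylor [Ta]).

**Lemma 3.1.** *Let $U^k$ be $\kappa_k$-films in $A$, or in sets exhausting $A$, with $\mu_k$ locally bounded and $|E_k|\to0$ locally. After relabelling and passing to a subsequence, the chambers converge in $L^1_{\rm loc}$ to those of a dry minimizer, and $\mu_k\rightharpoonup\mu$.*

*Proof.* Compactness of Caccioppoli partitions [AFP, Section 4.4] gives a limit $U$ without liquid. Let $V$ be a competitor for $U$ without liquid, possibly $U$ itself. Splice $V$ into $U^k$ along a sphere $\partial B$, and turn a ball of volume $|E_k\cap B|=o(1)$ into liquid. Then (F3) gives $\limsup\mu_k(B)\le\mu_V(B)$. Lower semicontinuity gives both assertions. ∎

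In this situation we write $U^k\to S$. The perimeter of each chamber converges, so by Reshetnyak's theorem its boundary converges as a varifold.

**Lemma 3.2.** *If $U^k\to S$ and $S_Y\neq\emptyset$, then $\kappa_k\to+\infty$, and every point of $S_Y$ is a limit of points of $E_k$.*

*Proof.* Suppose $\kappa_k\le C$ along a subsequence. Rescaling slowly around a point of $S_Y$, we may assume $S=\mathbf Y$ and $\limsup\kappa_k\le0$. The limit chamber $U_1$ is a wedge, with first variation $\int_LX\cdot e_1$. Choose $\psi\in C_c^\infty$ so that this is nonzero for $X=(\nabla_z^\perp\psi,0)$. Then the left side of (2.2) for $U_1^k$ has a nonzero limit.

Along indices with $\kappa_k\ge0$, the right side tends to zero. If $\kappa_k<0$, then $\Gamma_k\subset\Sigma_k$, so the boundary of the current $\partial U_1^k\setminus M_k$ is supported in $\Sigma_k$. It vanishes because $\mathcal H^{n-1}(\Sigma_k)=0$ [Fe, 4.1.20]. The flux of $X$ is the integral of the exact form $\pm d(\psi\,dy)$, so the right side is zero. This is a contradiction.

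If $E_k$ missed a fixed ball around a point of $S_Y$, then $U^k$ would be a $0$-film there, which we have just excluded. ∎

**Lemma 3.3.** *Let $U^k\to S$ and $\kappa_k\to+\infty$. Then, locally, $\kappa_k|E_k|\to0$ and $K_k\cup E_k\to S$ in Hausdorff distance. Near each point of $S_{\rm reg}$, for large $k$, there is no liquid and $K_k$ is a single minimal graph converging smoothly to $S$.*

*Proof.* **Step 1: $\kappa_k|E_k|$ is locally bounded.** Put $\pi_k=\kappa_k1_{E_k}$ and $\Pi_k=(I-\nu\otimes\nu)\mu_k$. Then (F2) reads $\nabla\pi_k=-\operatorname{div}\Pi_k$. Assume after rescaling that $B_3\Subset A$. Take a cutoff $\zeta\in C_c^\infty(B_3)$ equal to $1$ on $B_2$, and set
$$f=-\operatorname{div}(\zeta\Pi_k),\qquad q=\Delta^{-1}\operatorname{div}f.$$
Since $\operatorname{curl}f=0$ in $B_2$, the field $f-\nabla q=\Delta^{-1}\operatorname{div}\operatorname{curl}f$ is bounded by $C\mu_k(B_3)$ in $B_1$. Thus $|\pi_k-q-c_k|\le C$ in $B_1$ for some constant $c_k$.

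Now $q$ is a sum of second-order Riesz transforms of $\zeta\Pi_k$. The weak $(1,1)$ inequality, applied after mollification, gives $|B_1\cap\{|q|>t\}|\le C/t$. Since $\pi_k=0$ on most of $B_1$, we get $|c_k|\le C$, and then $|E_k\cap B_1|\le C/\kappa_k$.

**Step 2: convergence.** Since $S$ is stationary, every weak limit of $\pi_k$ is locally constant. At a point $x\notin S$ we therefore have $\limsup_k\Theta_k(x,r)=O(r)$. By (2.4), $K_k$ misses a fixed ball around $x$. So does $E_k$, because $\partial E_k\subset K_k$ and $|E_k|\to0$. Hence the constant is zero, and the Hausdorff convergence follows.

**Step 3: $\Gamma_k$ does not accumulate at $x\in S_{\rm reg}$.** Suppose $x_k\in\Gamma_k$ and $x_k\to x$. Fix a small $\eta>0$ and put $r=\eta/\kappa_k$. By (2.4), $\Theta_k(x_k,r)\to2$.

By (2.2) and the monotonicity formula for bounded mean curvature, each of two chambers touching at $x_k$ has perimeter at least $e^{-\eta}\omega_nr^n$ in $B_r(x_k)$. So each has perimeter at most $(1+2\eta)\omega_nr^n$, and no other chamber meets $B_{r/2}(x_k)$. Allard's theorem gives the description (2.3) on a disc of radius $c(n)r$. Now (2.5) and (2.4) give $\Theta_k(x_k,r)\ge2+c\eta^2$, a contradiction.

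**Step 4: neither does $\partial E_k$.** Near $x$, the closed sets $M_k$ and $\overline{E_k}$ are now disjoint. So (F2) and (2.4) hold for each of them separately. If both accumulated at $x$ along one subsequence, the density of $\mu$ at $x$ would be at least $2+1$, which is false.

If only $\partial E_k$ accumulates at $x$, take a limit chamber $U_1$ adjacent to $x$. Near $x$, (2.2) becomes $\int_{\partial U_1^k}\operatorname{div}_KX=\kappa_k\int_{U_1^k}\operatorname{div}X$. The left side is bounded, while the right side diverges for a suitable $X$.

Thus there is no liquid near $x$, and Allard's theorem applies to $\mu_k/2$. ∎

**Lemma 3.4.** *Let $U^k\to\mathbf Y$ in $B_1$. Let $x_k\in\overline{E_k}\cap B_{3/4}$, $r_k\to0$ and $\kappa_kr_k\to\infty$. Then a subsequence of $(U^k-x_k)/r_k$ converges in $\mathbb R^{n+1}$ to a rotation of $\mathbf Y$.*

*Proof.* By Lemmas 3.2 and 3.3, $\operatorname{dist}(x_k,L)\to0$. By (2.4), $\limsup\Theta_k(x_k,\rho_k)\le3$ whenever $\rho_k\to0$. So every rescaling as in the statement subconverges to a dry minimizer $S$ with $\Theta(0,\infty)\le3$. Moreover $0\in S\setminus S_{\rm reg}$ by Lemma 3.3.

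If $S_Y$ contains a point, monotonicity shows that $S$ is a cone about that point. Then $S$ is a rotation of $\mathbf Y$, since $0$ must lie on its spine.

Let $D_k(r)$ be the $d_1$-distance from the measure of $(U^k-x_k)/r$ to the set of rotations of $2\mathcal H^n\llcorner\mathbf Y$. It is continuous in $r$, and tends to zero locally uniformly on $(0,1/8]$. Suppose $D_k(r_k)\ge\varepsilon$ for some $0<\varepsilon<\varepsilon_S$. Then $D_k(\rho_k)=\varepsilon$ for some $\rho_k\ge r_k$ with $\rho_k\to0$. The limit at scale $\rho_k$ has $S_Y\ne\emptyset$, so it is a rotation of $\mathbf Y$. This contradicts $D_k(\rho_k)=\varepsilon$.

Hence $D_k(r_k)\to0$, and the limit at scale $r_k$ has $S_Y\ne\emptyset$. ∎

## 4. Decay above the scale of the border

### The linear problem

Let $\mathbb H=\{(s,y):s>0\}$, and let $T_\tau$ be the triangle $\{z:z\cdot e_j<\tau\text{ for all }j\}$. A *test function* is a product $f=\zeta(s)\xi(y)$ of smooth compactly supported functions, with $\zeta=1$ near $0$.

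Fix a test function $f$ and $b\in\mathbb R^2$. Choose $\tilde\zeta\in C_c^\infty(\mathbb R^2)$ equal to $1$ near $0$, and equal to $\zeta(z\cdot e_j)$ near the $j$-th ray. Put $X=(\tilde\zeta(z)\xi(y)b,0)$, and take $\tau$ so small that $\tilde\zeta=1$ on $T_\tau$.

Consider a film whose liquid, on the support of $X$, lies in $\{z\in T_\tau\}$. Suppose that for $z\notin T_\tau$ it consists of three graphs
$$\{(se_j+h_j(s,y)e_j^\perp,y):s\ge\tau\}$$
that are small in $C^1$. We claim that
$$\Big|\sum_j(b\cdot e_j^\perp)\int_{s>\tau}\nabla h_j\cdot\nabla f\Big|\le C\sum_j\int_{s>\tau}|\nabla h_j|^2+C\int_{\{z\in T_\tau\}}|\nu_y|\,d\mu.\tag{4.1}$$
The integrals are restricted to the supports of $f$ and $X$, and $C$ does not depend on $\tau$.

To see this, insert $X$ in (F2). Where $z\in T_\tau$, we have $\operatorname{div}X=0$ and $|\operatorname{div}_KX|\le C|\nu_y|$. The $j$-th graph contributes twice
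$$\int_{s>\tau}(b\cdot e_j)\partial_sf+(b\cdot e_j^\perp)\nabla h_j\cdot\nabla f+O(|\nabla h_j|^2).$$
The first terms cancel because $\sum e_j=0$. This proves (4.1).

Call $v=(v_1,v_2,v_3)\in W^{1,1}_{\rm loc}(\overline{\mathbb H})$ a *Jacobi field* if it is harmonic in $\mathbb H$, $\sum v_j=0$ on $\{s=0\}$, and
$$\sum_j(b\cdot e_j^\perp)\int_{\mathbb H}\nabla v_j\cdot\nabla f=0\quad\text{for all $b$ and all test functions $f$.}\tag{4.2}$$
By Weyl's lemma, the odd reflection of $\sum v_j$ and the even reflections of $\sum(b\cdot e_j^\perp)v_j$ are then harmonic on $\mathbb R^n$.

### The decay estimate

Let $N_t$ denote the closed $t$-neighbourhood. For $x\in\overline E$, let $\beta(x,r)\le1$ be the least $\beta$ for which some rotation $O$ satisfies
$$K\cap B_r(x)\subset N_{\beta r}(x+O\mathbf Y),\qquad\overline E\cap B_r(x)\subset N_{\beta r}(x+OL).\tag{4.3}$$

Let $U^k\to\mathbf Y$ in $B_1$. Consider $x\in\overline{E_k}\cap B_{3/4}$ and $R_0/\kappa_k\le r\le1/32$. By Lemmas 3.2–3.4, if $R_0$ and $k$ are large, then $(U^k-x)/r$ is as close as we wish in $B_4$ to a rotation of $\mathbf Y$. Its liquid is Hausdorff close to the spine, and away from the spine it consists of three smooth minimal graphs. For such pairs $(x,r)$ this has two consequences.

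- **(P1)** If $B_{r'}(x')\subset B_r(x)$ and $r'\ge r/2$, the optimal cones $O\mathbf Y$ and $O'\mathbf Y$ differ by a rotation of size at most $C(\beta(x,r)+\beta(x',r'))$. This is because both cones approximate the same three graphs.
- **(P2)** If $x'\in K_k$ and $\operatorname{dist}(x',\overline{E_k})=|x'-x|=r/2$, then $K_k$ is a single minimal graph near $x'$. By the interior gradient estimate, its normal is within $C\beta(x,r)$ of the normal of a face of the optimal cone.

**Proposition 4.1.** *Let $U^k\to\mathbf Y$ in $B_1$. There are $C$ and $\delta_k\to0$ such that, for large $k$, all $x\in\overline{E_k}\cap B_{5/8}$ and all $r\le1/32$, the inclusions (4.3) hold with $O=I$ and $\beta=\delta_k+C(\kappa_kr)^{-1/2}$.*

*Proof.* We blow up at a worst scale, in the spirit of [Si2]. Put $d(x)=3/4-|x|$ and
$$Q_k=\sup\Big\{\frac{\beta_k(x,r)}{(r/d(x))^{1/2}+(\kappa_kr)^{-1/2}}:\ x\in\overline{E_k},\ 0<r\le d(x)\Big\}<\infty.$$
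It suffices to show that $Q_k$ is bounded. Indeed, summing (P1) over dyadic radii between $r$ and $r_1$ then bounds the total rotation by $C(r_1^{1/2}+(\kappa_kr)^{-1/2})$. At radii above $r_1$ we use $U^k\to\mathbf Y$, and we let $r_1\to0$ slowly. Radii below $R_0/\kappa_k$ are covered by enlarging $C$.

Suppose $Q_k\to\infty$, and choose $(x_k,r_k)$ attaining at least $Q_k/2$. Since $\beta\le1$, we have $r_k/d(x_k)\to0$ and $\kappa_kr_k\to\infty$. Translate, dilate and rotate so that $x_k=0$, $r_k=1$ and the optimal cone is $\mathbf Y$.

Put $\varepsilon=\beta_k(0,1)$. By Lemma 3.4, $\varepsilon\to0$ and the rescaled films converge to $\mathbf Y$. By the choice of $(x_k,r_k)$, their multipliers satisfy $\varepsilon^2\kappa_k\to\infty$. For the same reason, for bounded $x\in\overline{E_k}$ and bounded $\rho$,
$$\beta_k(x,\rho)\le3\varepsilon\max\{\rho^{1/2},\rho^{-1/2}\}.$$
In particular (P1) and (P2) apply for $\rho\ge\varepsilon^2$. Summing (P1), the optimal cone at $(x,\rho)$ differs from $\mathbf Y$ by at most $C\varepsilon\rho^{-1/2}$ when $\varepsilon^2\le\rho\le1$. For these radii, locally uniformly in $x\in\overline{E_k}$,
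$$K_k\cap B_\rho(x)\subset N_{C\varepsilon\sqrt\rho}(x+\mathbf Y),\qquad\overline{E_k}\cap B_\rho(x)\subset N_{C\varepsilon\sqrt\rho}(x+L).\tag{4.4}$$
Likewise, for fixed $\rho\ge1$, the sets $K_k\cap B_\rho$ and $\overline{E_k}\cap B_\rho$ lie within $C\varepsilon\rho^{3/2}$ of $\mathbf Y$ and $L$ respectively, with $C$ independent of $\rho$.

*The limit.* The normalized heights $h_j^k/\varepsilon$ subconverge smoothly in $\mathbb H$ to harmonic functions $v_j$, with growth at most $\rho^{3/2}$. By Lemma 3.2, for every $y$ there are points $(z_k,y_k)\in\overline{E_k}$ tending to $(0,y)$. For any such points, and any limit $b$ of $z_k/\varepsilon$, (4.4) gives
$$|v_j(s,y')-b\cdot e_j^\perp|\le C(s+|y-y'|)^{1/2}\quad\text{near }(0,y).\tag{4.5}$$
So $v$ is continuous up to $\{s=0\}$, $\sum v_j=0$ there, and $v(0)=0$. Locally, $|\nabla v|\le Cs^{-1/2}$.

*The boundary condition.* By (4.4), the liquid over a cube in $\mathbb R^{n-1}$ of side $\rho\ge\varepsilon^2$ has diameter at most $C\rho$. Hence, by (2.4), $\mu_k(N_\rho(E_k))\le C\rho$ locally. At distance $\rho\ge\varepsilon^2$ from the liquid, (P2) gives $|\nu_y|\le C\varepsilon\rho^{-1/2}$. A dyadic sum yields, locally,
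$$\int_{\{z\in T_\tau\}}|\nu_y|\,d\mu_k\le C\varepsilon^2+C\varepsilon\sqrt\tau .$$
Divide (4.1) by $\varepsilon$, let $k\to\infty$, and then let $\tau\to0$. This gives (4.2), so $v$ is a Jacobi field.

*The contradiction.* The reflections of $v$ grow subquadratically, so they are affine. Thus $v_j=\alpha s+(By)\cdot e_j^\perp$ for a number $\alpha$ and a linear map $B$. Let $O_k=\exp(\varepsilon\mathcal A)$, where $\mathcal A(z,y)=(\alpha z^\perp+By,-B^Tz)$.

By (4.5), the liquid in $B_2$ lies within $o(\varepsilon)$ of $O_kL$. At distance at least $\tau$ from $L$, the set $K_k\cap B_1$ lies within $o(\varepsilon)$ of $O_k\mathbf Y$. Closer to $L$, it lies within $C\varepsilon\sqrt\tau+o(\varepsilon)$ of $O_k\mathbf Y$, by (4.4). For small $\tau$ this contradicts $\beta_k(0,1)=\varepsilon$. ∎

## 5. The planar border

We use the following consequence of [No, Theorems 1.4 and 1.8, Remark 1.9].

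**Planar inequality (Novack).** *Let a planar configuration with three chambers agree with the three $120^\circ$ sectors outside a compact set, and let its liquid have area $m$. Then its perimeter is at least that of the sectors minus $2\sqrt{am}$. If $m=a$, equality holds only for $G$.*

To derive this, rescale a very large disc to the unit disc, so that the liquid area is small. The cited results show that every minimizer with these boundary data consists of three congruent circular arcs meeting in cusps, joined by segments to the three boundary points. The common tangents of three congruent, mutually tangent circles meet at $120^\circ$. So the minimizer is a dilation of $G$, and $G$ saves perimeter $2\sqrt3-\pi=2a$.

The statement also holds with extra bounded chambers. Merge them into the third chamber. This does not increase the perimeter, and it strictly decreases it if $G_3$ was subdivided.

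Fix $R\ge10$ and put $T=T_R$. Consider a configuration $V$ in $T$ whose trace on the $j$-th side switches once, between the same two chambers as for $G$. Define
$$\operatorname{ex}(V)=\mu_V(T)+|E_V|-(6R-a),$$
so that $\operatorname{ex}(G)=0$. Extend $V$ by segments from the three switching points to the points $R'e_j$, and then by the rays. The planar inequality gives, as $R'\to\infty$,
$$\operatorname{ex}(V)\ge\big(\sqrt{|E_V|}-\sqrt a\big)^2\ge0.\tag{5.1}$$

The curve $\gamma_i=\partial G_i\cap\overline T$ consists of an arc of length $\pi/3$ and two segments. Fix a smooth vector field $\mathbf n_i$ along it with $\mathbf n_i\cdot\nu_i>0$. We require that, in a neighbourhood of each closed segment, $\mathbf n_i$ is the constant outer normal of that segment.

For $\eta=(\eta_i)$, let $G[\eta]$ be bounded by the curves $\gamma_i+\eta_i\mathbf n_i$. On the segment shared by $\gamma_i$ and $\gamma_j$, define the *gap* $g=-(\eta_i+\eta_j)$. Call $\eta$ *admissible* if:

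- $\|\eta\|_{W^{1,\infty}}\le\delta_0$ and the chambers of $G[\eta]$ are disjoint, so that $g\ge0$;
- $g=0$ at the three outer endpoints $Re_j$;
- $\eta=0$ at $Re_1$ and $Re_2$.

If $\eta$ is admissible and $\delta_0$ is small, then $\chi\eta$ is admissible for $0\le\chi\le1$. Indeed, near the segments and cusps, disjointness is an affine inequality in $\eta$, and elsewhere it is automatic.

**Lemma 5.1.** *For small $\delta_0=\delta_0(R)$ and all admissible $\eta$,*
$$c\Big(\int g+\|\eta\|_{H^1}^2\Big)\le\operatorname{ex}(G[\eta])\le C\Big(\int g+\|\eta\|_{H^1}^2\Big).$$

*Proof.* Write the displacement as $X=\eta\mathbf n=\varphi\nu+\tau\gamma'$, and let $k\in\{0,1\}$ be the curvature. The length of one curve changes by
$$\int k\varphi+\tfrac12\int(\varphi'-k\tau)^2+O(\delta_0\|\eta\|^2_{H^1}).$$
The area of its chamber changes by
$$\int\varphi+\tfrac12\int X\times X'=\int\varphi+\tfrac12\int(k\varphi^2-2\tau\varphi'+k\tau^2).$$
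Since $\tau=0$ wherever $k=0$, subtracting and summing gives
$$\operatorname{ex}(G[\eta])=\int g+\tfrac12\mathcal Q(\varphi)+O(\delta_0\|\eta\|^2_{H^1}),\qquad\mathcal Q(\varphi)=\sum_i\int_{\gamma_i}(\varphi_i'^2-k\varphi_i^2).\tag{5.2}$$
This proves the upper bound.

Suppose $\varphi$ has zero gap. Then $\varphi_1,-\varphi_2,\varphi_3$, read along the three arcs in succession, form an $H^1$ function on $[0,\pi]$ with opposite end values. By Wirtinger's inequality for antiperiodic functions, $\mathcal Q(\varphi)\ge0$ and the null space is two-dimensional. The null space therefore consists of the translations $\varphi_i=b\cdot\nu_i$. A translation that vanishes at $Re_1$ and $Re_2$ is zero.

Now suppose $\|\eta\|^2_{H^1}\le C\operatorname{ex}(G[\eta])$ fails for all $C$ and $\delta_0$. Then there are admissible $\eta^m\to0$ in $W^{1,\infty}$ with $\operatorname{ex}(G[\eta^m])=o(t_m^2)$, where $t_m=\|\eta^m\|_{H^1}$. By (5.2), $\int g_m\le Ct_m^2$ and $\mathcal Q(\varphi^m/t_m)\le o(1)$.

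A weak limit of $\varphi^m/t_m$ thus has zero gap and $\mathcal Q\le0$, so it vanishes. Then $\mathcal Q(\varphi^m/t_m)\le o(1)$ forces strong convergence to zero, a contradiction. The bound on $\int g$ now follows from (5.2). ∎

## 6. Proof of Theorem 4

Let $U$ be as in Theorem 4. Constants in this section may depend on $U$.

### Step 1: the faces and the core

Apply Proposition 4.1 to the blow-down sequence and let $k\to\infty$. For all $x\in\overline E$ and $r>0$ we get
$$K\cap B_r(x)\subset N_{C\sqrt r}(x+\mathbf Y),\qquad\overline E\cap B_r(x)\subset N_{C\sqrt r}(x+L).\tag{6.1}$$
By Lemma 3.4 and (6.1), $(U-x_k)/r_k\to\mathbf Y$ whenever $x_k\in\overline E$ and $r_k\to\infty$. So Lemmas 3.2 and 3.3 apply uniformly at large scales.

In particular $E\neq\emptyset$, and for large $r$ every point of $(x+L)\cap\overline B_r(x)$ is within $r/2$ of $\overline E$. Iterating, we find for each $y$ a point $z_0(y)$ with $\operatorname{dist}((z_0(y),y),\overline E)\le C$.

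Outside a tube $\{|z-z_0(y)|\le C\}$ there is then no liquid, and $K$ consists of three minimal graphs $z\cdot e_j^\perp=h_j(z\cdot e_j,y)$. We call them the *faces*. By (6.1) and interior estimates,
$$|h_j-z_0(y)\cdot e_j^\perp|\le C|z-z_0(y)|^{1/2},\qquad|\nabla h_j|\le C|z-z_0(y)|^{-1/2}.\tag{6.2}$$
The faces separate three distinct chambers $U_1,U_2,U_3$. Any other chamber lies in the tube.

Fix a large $R$. By (6.2) and the contraction principle, there is a unique $\phi(y)$ within $R/10$ of $z_0(y)$ such that $(\phi(y)+Re_j,y)$ lies on the $j$-th face for $j=1,2$. The function $\phi$ is smooth, with $|\phi-z_0|\le C\sqrt R$ and $|\nabla\phi|\le CR^{-1/2}$. Translate so that $\phi(0)=0$. From now on constants may depend on $R$.

The *core* over a set $F\subset\mathbb R^{n-1}$ is
$$\mathcal T_F=\{(z,y):y\in F,\ z-\phi(y)\in T_R\}.$$
Outside the core we describe the faces by
$$v_j(s,y)=h_j\big(s+R+\phi(y)\cdot e_j,\ y\big),\qquad(s,y)\in\mathbb H .$$
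Then $|\nabla v_j|$ is comparable to $|\nabla h_j|$, and $v_j(0,y)=\phi(y)\cdot e_j^\perp$ for $j=1,2$. The sum $\sum_jv_j(0,y)$ is the offset of the third face from the midpoint of its side. It is bounded.

### Step 2: the excess

Let $V_y$ be the slice of $U$ in the core, translated by $-\phi(y)$. By the coarea formula,
$$\mathcal E(F):=J(\mathcal T_F)-(6R-a)|F|=\int_F\operatorname{ex}(V_y)\,dy+\int_{\mathcal T_F}(1-|\nu_z|)\,d\mu .$$
Both terms are nonnegative, the first by (5.1). Also $1-|\nu_z|\ge|\nu_y|^2/2$.

Let $\mathfrak m$ be the measure on $\overline{\mathbb H}$ that equals $\mathcal E$ on $\{s=0\}$ and $|\nabla v|^2\,ds\,dy$ on $\mathbb H$. Put
$$I_r=(-r,r)^{n-1},\qquad H_r=[0,r)\times I_r,\qquad\mathcal D(r)=\mathfrak m(H_r).$$
By (6.1), (6.2) and the energy bound, for $r\ge2$,
$$\mathcal D(r)\le Cr^{n-1}\log r,\qquad\operatorname{osc}_{H_r}v+\sup_{I_r}|\phi|\le C\sqrt r.\tag{6.3}$$

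**Claim 1.** *If $\mathcal E\equiv0$, then $\phi$ is constant and $U=(\phi+G)\times\mathbb R^{n-1}$.*

In this case $\nu_y=0$ in the core. The faces are minimal, so they are flat inside the core, and hence everywhere by analyticity. By (6.2) they are parallel to the faces of $\mathbf Y$. Thus $\phi$ is constant, say $\phi=0$, and $U=V\times\mathbb R^{n-1}$. Outside $T_R$, the configuration $V$ consists of three half-lines with constant offsets $h_1=h_2=0$ and $h_3$.

Testing (F2) with a cutoff of the rotation field $z^\perp$ gives $h_1+h_2+h_3=0$. So $V$ agrees with the sectors outside $T_R$. Since $\operatorname{ex}(V)=0$, (5.1) and the equality case of the planar inequality give $V=G$. This proves Claim 1.

Tile $\mathbb R^{n-1}$ by the unit cubes $Q$ of the integer grid. Call $Q$ *good* if $V_y=G[\eta(\cdot,y)]$ for all $y\in2Q$, where $\eta(\cdot,y)$ is admissible and $|\nabla_y\eta|\le\delta_0$. Otherwise call $Q$ *bad*.

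**Claim 2.** *There are $N\geq 3$ and $c_0>0$ such that $\mathcal E(NQ)\ge c_0$ for every bad cube $Q$.*

Otherwise there are bad cubes $Q_k$ with $\mathcal E(kQ_k)\to0$. Translate the centres of their cores to the origin. By compactness of $(1,r_0)$-minimizers and splicing, a subsequence converges, together with its perimeter measures, to an entire minimizer. The faces and $\phi$ converge smoothly, so the limit has the structure of Step 1 and has $\mathcal E\equiv0$.

By Claim 1 the limit is the standard border, whose chambers have $C^{1,1}$ boundaries. The density estimates and the regularity theorem for $(\Lambda,r_0)$-minimizers [Mag, Chapters 21 and 26] show that extra chambers disappear locally and that the three boundaries converge in $C^1$. So $Q_k$ is good for large $k$. This proves Claim 2.

Put $Q^*=[0,N]\times NQ$. We have
$$\int_Q|\nabla\phi|^2+\int_Q\Big|\sum_jv_j(0,y)\Big|^2\le C\,\mathfrak m(Q^*)\quad\text{for every }Q,\tag{6.4}$$
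$$\int_Q\Big(\int g+\|\eta\|_{H^1}^2+\|\nabla_y\eta\|_{L^2}^2\Big)dy\le C\,\mathfrak m(Q^*)\quad\text{for good }Q.\tag{6.5}$$

To prove these, note first that $|\nabla\phi|$ is bounded by $C\sum_j|\nabla_yh_j|$, evaluated on the boundary of the core. Each derivative of $h_j$ solves a linear elliptic equation, so the interior $L^2$–$L^\infty$ estimate bounds the first term in (6.4).

Next, on a good cube $\nu_y=-(\nabla\phi+\mathbf n\otimes\nabla_y\eta)^T\nu_z$. Hence $|\nabla_y\eta|\le C(|\nu_y|+|\nabla\phi|)$. Together with Lemma 5.1 this gives (6.5).

Finally, on a good cube $|\sum v_j(0,y)|$ is the value of $|\eta|$ at $Re_3$, which (6.5) controls. On a bad cube it is bounded, and Claim 2 applies.

### Step 3: a comparison inequality

**Claim 3.** *Let $b\in\mathbb R^2$ and $\bar v=(b\cdot e_j^\perp)_j$. Let $N<\rho<\rho'$ be integers and put $l=\rho'-\rho$. If $l^{-1}\sup_{H_{\rho'}}|v-\bar v|$ is small enough, then*
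$$\mathcal D(\rho)\le C\big(\mathcal D(\rho'+N)-\mathcal D(\rho-N)\big)+\frac C{l^2}\Big(\int_{H_{\rho'}}|v-\bar v|^2+\int_{I_{\rho'}}|\phi-b|^2\Big).\tag{6.6}$$

To prove this, translate so that $b=0$. Take a Lipschitz function $\chi:\overline{\mathbb H}\to[0,1]$ with $\chi=0$ on $H_\rho$, $\chi=1$ outside $H_{\rho'}$, and $|\nabla\chi|\le1/l$. Put $\chi_0(y)=\chi(0,y)$. We build a competitor whose faces are
$$(s,y)\mapsto\Big(\big(s+R+\chi\,\phi\cdot e_j\big)e_j+\chi v_je_j^\perp,\ y\Big).$$
By the smallness assumption, these are disjoint graphs $\hat h_j$, with $|\nabla\hat h_j|\le C|\nabla(\chi v_j)|$.

The core of the competitor has slices $\chi_0\phi+T_R$. After translation by $-\chi_0\phi$, they are filled with:

- $G$, over $I_\rho$;
- $V_y$, outside $I_{\rho'}$;
- $G[\chi_0\eta]$, over the good cubes in $I_{\rho'}\setminus I_\rho$;
- liquid only, over the bad cubes in $I_{\rho'}\setminus I_\rho$.

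The pieces match, except along the boundary of the core over a bad cube. The competitor equals $U$ outside a compact set.

On a large prism $T_{R'}\times I_{R'}$, the energy of $U$ is
$$\text{const}+\mathcal E(I_{R'})+2\sum_j\int\Big(\sqrt{1+|\nabla h_j|^2}-1\Big),$$
where the integrals run over the faces outside the core. The constant does not depend on $\phi$, because $\sum_j\phi\cdot e_j=0$. The same formula holds for the competitor, with an additional cost of at most $C$ for each filled bad cube.

The competitor has no excess over $H_\rho$. Its remaining excess in the modified region is bounded as follows.

- Each filled bad cube costs at most $C$, hence at most $C\mathfrak m(Q^*)$ by Claim 2.
- Each modified good cube costs at most $C\mathfrak m(Q^*)+Cl^{-2}\int_Q|\phi|^2$, by Lemma 5.1, (6.4) and (6.5).
- The faces cost at most $C\int_{H_{\rho'}\setminus H_\rho}(|\nabla v|^2+l^{-2}|v|^2)$.

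The excess of $U$ in the modified region is at least $c\,\mathcal D(\rho)$. Minimality and the bounded overlap of the sets $Q^*$ give (6.6).

### Step 4: the excess vanishes

Suppose $\mathcal D\not\equiv0$. By (6.3), $\mathcal D(r)/r^{n-1/2}\to0$. So there are radii $r=r_k\to\infty$ with $\mathcal D(r)>0$ and
$$\mathcal D(tr)\le2t^{n-1/2}\mathcal D(r)\quad\text{for all }t\ge1.\tag{6.7}$$
Put $\varepsilon^2=\mathcal D(r)/r^n\to0$ and
$$w^k(s,y)=\frac{v(rs,ry)-\bar v^k}{\varepsilon r},$$
where $\bar v^k$ is the mean of $v$ on $H_r$. By (6.7), $w^k$ is bounded in $H^1_{\rm loc}(\overline{\mathbb H})$.

By (6.4), the functions $\sum_jv_j(0,ry)/(\varepsilon r)$ have squared $L^2$ norm $O(1/r)$ on bounded sets. Hence $\sum_j\bar v_j^k=O(\varepsilon r)$, and we may adjust $\bar v^k$ so that its components sum to zero. Then $\bar v_j^k=b_k\cdot e_j^\perp$ for some $b_k\in\mathbb R^2$. Any weak limit $w$ satisfies $\sum w_j=0$ on $\{s=0\}$.

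The shift between $v_j$ and $h_j$ is $o(r)$, so $w_j$ is also the limit of $(h_j(r\,\cdot)-\bar v_j^k)/(\varepsilon r)$. It is therefore harmonic. For the rescaled film $U/r$, Cauchy–Schwarz and (6.7) give, locally and for large $k$,
$$\int_{\{z\in T_\tau\}}|\nu_y|\,d\mu\le C\sqrt\tau\,\varepsilon,\qquad\int_{s>\tau}|\nabla h_j|^2\le C\varepsilon^2 .$$
So (4.1) shows that $w$ is a Jacobi field.

By (6.7), $t^{-n}\int_{H_t}|\nabla w|^2\to0$ as $t\to\infty$. The harmonic reflections of $w$ are therefore constant. Absorbing the constant into $b_k$, we may assume $w=0$. Compactness of the Sobolev and trace embeddings gives
$$\int_{H_{2r}}|v-\bar v^k|^2+\int_{I_{2r}}|\phi-b_k|^2=o\big(r^2\mathcal D(r)\big).$$
Together with (6.3), this also gives $\sup_{H_{2r}}|v-\bar v^k|=o(r)$.

Fix an integer $m$. For large $k$, choose $m$ intervals $[\rho,\rho']$ with integer endpoints and length at least $r/(2m)$, whose $N$-neighbourhoods are disjoint and lie in $[r,2r]$. For one of them,
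$$\mathcal D(\rho'+N)-\mathcal D(\rho-N)\le\mathcal D(2r)/m.$$
Now (6.6) and (6.7) give
$$\mathcal D(r)\le\frac Cm\mathcal D(r)+m^2\,o(\mathcal D(r)).$$
This is false for $m>2C$ and large $k$. Hence $\mathcal D\equiv0$, and Claim 1 proves Theorem 4. ∎

## 7. Proof of Theorem 1

By scaling and Lemma 3.1, it suffices to take films $U^k\to\mathbf Y$ in $B_1$ and prove the conclusions for large $k$. Lemma 3.2 gives $\kappa_k\to+\infty$.

### Step 1: removing the volume constraint

For $x\in\overline{E_k}\cap B_{5/8}$, consider the $1$-film $\kappa_k(U^k-x)$. By (2.4), its energy is bounded on each ball, uniformly for large $k$. We claim that, for some $R_1,c>0$ and all large $k$, its liquid $\tilde E$ satisfies
$$c\le|\tilde E\cap B_{R_1}|\le|B_{R_1}|-c.\tag{7.1}$$

The upper bound follows from Proposition 4.1. If the lower bound failed for all $R_1$ and $c$, a sequence of these $1$-films would have a dry limit in $\mathbb R^{n+1}$. By Lemma 3.4, this limit is close to a rotation of $\mathbf Y$ at a large scale, so it has a triple-junction point. This contradicts Lemma 3.2, since the multipliers equal $1$.

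Sets with bounded perimeter satisfying (7.1) form a compact family in $L^1(B_{R_1})$. So there is a field $X\in C_c^1(B_{R_1})$ with $\|X\|_{C^1}\le C$ and $\int_{\tilde E}\operatorname{div}X=1$. The map $\mathrm{id}+tX$ changes the liquid volume by $t+O(t^2)$. By (F2), it changes $J$ by only $O(t^2)$.

Now take any $x_k\in\overline{E_k}\cap B_{1/2}$ and put $\tilde U^k=\kappa_k(U^k-x_k)$. Fix $\rho$ and a large integer $m$. By Lemmas 3.4 and 3.2, for large $k$ there are $m$ disjoint balls of radius $R_1$, centred on the liquid and disjoint from $B_\rho$.

Suppose a competitor $V$ in $B_\rho$ changes the liquid volume by $t$. Compensate by $-t/m$ in each of the $m$ balls. Then (F3) gives
$$J(\tilde U^k;B_\rho)\le J(V;B_\rho)+Ct^2/m,\qquad|t|\le|B_\rho|.$$
By (2.1), the chambers of $\tilde U^k$ are therefore $(2,r_0)$-minimizers in $B_\rho$ for large $k$, with a uniform $r_0$. Since $m$ and $\rho$ are arbitrary, a subsequence converges to an entire minimizer.

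The blow-down of this minimizer is $\mathbf Y$, by Lemma 3.4 and Proposition 4.1. By Theorem 4 it is a translate of $G\times\mathbb R^{n-1}$. As in Claim 2, exactly three chambers of $\tilde U^k$ meet any fixed large ball, and their boundaries converge in $C^1$. By (2.2), they are locally bounded in $W^{2,p}$ for every $p<\infty$.

### Step 2: the transition set

Near a cusp line of the limit, use coordinates $(t,y)$, with $t$ increasing into the liquid. Then (2.3) holds with $\kappa=1$, and
$$w=w_k\to\bar w=2\Big(1-\sqrt{1-t_+^2}\Big)\quad\text{in }C^1 .$$
By (2.5), $w=0$ for $t\le-o(1)$. Clearly $w>0$ for $t\ge o(1)$. The same two observations exclude transition points away from the cusp lines.

We first need uniform second-derivative bounds. Let $d$ be the distance to $\{w=0\}$. Harnack's inequality and gradient estimates in (2.3) give $w\le Cd^2$ and $|\nabla w|\le Cd$. The uniform $C^{1,3/4}$ bound and interior estimates give, in $\{w>0\}$,
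$$|D^2u_i|\le Cd^{-1/4},\qquad|D^3u_i|\le Cd^{-5/4}.$$
Write $\mathcal Mu=\mathsf a(\nabla u):D^2u$, and put
$$\mathcal P=\mathsf a(\nabla u_1):D^2,\qquad q=\big(\mathsf a(\nabla u_1)-\mathsf a(\nabla u_2)\big):D^2u_2 .$$
Then
$$\mathcal Pw=2\cdot1_{\{w>0\}}+q,\qquad\mathcal P(u_1+u_2)=q .$$
The function $q$ vanishes on $\{w=0\}$, and elsewhere $|q|\le Cd^{3/4}$ and $|\nabla q|\le Cd^{-1/2}$. So $q$ is bounded in $C^{0,1/2}$. Schauder estimates bound $D^2(u_1+u_2)$, and on balls of radius $d/2$ they bound $D^2w$.

Hence $|D^2u_i|\le C$, and consequently $|D^3u_i|\le C/d$, $|q|\le Cd$ and $|\nabla q|\le C$. Differentiating the equation gives $|\mathcal P\partial_ew|\le C$ in $\{w>0\}$ for every unit vector $e$.

We now use Caffarelli's directional monotonicity argument [Ca]. Fix a small $\theta>0$, and let $e$ be any unit vector with $t$-component at least $\theta$. For a small fixed $\sigma>0$, put
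$$\Phi=\sigma\partial_ew-w,\qquad\rho=\sigma\theta/2.$$
Then $\mathcal P\Phi\le-1$ in $\{w>0\}\cap B_{2\rho}$. Since $\bar w\le t_+\partial_t\bar w$, we also have $\Phi\ge-o(1)$ in $B_{2\rho}$.

Suppose $\Phi(x_0)<0$ for some $x_0\in B_\rho$. Then $w(x_0)>0$. For a small fixed $c>0$, the function $\Phi+c|x-x_0|^2$ is a supersolution in $\{w>0\}\cap B_\rho(x_0)$. For large $k$ it is nonnegative on the boundary of this set. This contradicts the maximum principle.

So $\partial_ew\ge0$ in $B_\rho$ for all such $e$. It follows that, near the origin,
$$\{w=0\}=\{t\le f_k(y)\},\qquad f_k\to0,\quad\operatorname{Lip}f_k\le2\theta .$$
The contact set has positive density at every free boundary point. These points are therefore regular, and the free boundary is $C^{1,\beta}$ by [FGS], which applies because $\mathsf A$ is Lipschitz.

### Step 3: conclusion

The points $x_k$ and the number $\theta$ were arbitrary. So, for each fixed $R$ and all large $k$, the local description in (i)–(iii) holds within distance $R/\kappa_k$ of every point of $\overline{E_k}\cap B_{1/2}$. Points of $K_k$ in the cylinder that are farther from the liquid are smooth dry points, by (P2) and Lemma 3.3. This proves (i).

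The liquid in $B_{3/4}$ lies within $o(1)$ of $L$. By Proposition 4.1, two liquid points in the same slice are at distance at most $C/\kappa_k$. So each slice contains at most one border.

The set of $y$ with $|y|<1/3$ whose slice meets $\overline{E_k}\cap\{|z|<1/4\}$ is nonempty and relatively closed. It is open by the local description. Hence every slice contains exactly one border, and (ii) and (iii) follow. ∎

## 8. Proofs of Theorems 2 and 3

Suppose $U^k\to S$ and $\kappa_k\to+\infty$. Apply Theorem 1 at a small fixed scale around each point of $S_Y$, and Lemma 3.3 elsewhere. This gives:

$(\ast)$ *On compact sets disjoint from $S_*$, the set $Z_k$ is eventually empty and $\kappa_k^2|E_k|$ is bounded.*

**Proof of Theorem 2.** Scale so that $r=1$. Let $(\sigma,q)$ be either of the pairs
$$\big(\kappa^2\mathcal L^{n+1}\llcorner E,\ n-1\big),\qquad\big(\kappa^{3-\eta}\mathcal L^{n+1}\llcorner N_{1/\kappa}(Z),\ n-2+\eta\big).$$
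In both cases $\sigma(B_\rho(x))/\rho^q$ is scale invariant, and is at most $C(\kappa\rho)^{n+1-q}$. Let $m$ be its supremum over balls with $B_{4\rho}(x)\subset B_{3/4}$. We claim that $m\le C(n,\Lambda,q)$.

Otherwise take films with $m_k\to\infty$, and balls attaining at least $m_k/2$. Their radii satisfy $\kappa_k\rho_k\to\infty$. Rescale these balls to $B_1$. By (2.4) and Lemma 3.1, a subsequence has a dry limit $S'$ in $B_4$.

The rescaled measures $\sigma_k/m_k$ subconverge in $B_2$ to a measure $\sigma$ with $\sigma(\overline B_1)\ge1/2$ and $\sigma(B_\rho(x))\le\rho^q$ for small $\rho$. By $(\ast)$, $\sigma$ is concentrated on $S'_*$. But $\mathcal H^q(S'_*)=0$ because $q>n-2$. Hence $\sigma=0$, a contradiction.

The first pair gives the volume bound. The second gives $|N_{1/\kappa}(Z)\cap B_{5/8}|\le C\kappa^{\eta-3}$. A maximal $1/\kappa$-separated subset of $Z\cap B_{1/2}$ therefore has at most $C\kappa^{n-2+\eta}$ points. ∎

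**Proof of Theorem 3.** By Lemmas 2.1 and 3.1, $S$ is locally a dry limit of films. Lemma 3.2 gives $\kappa_k\to+\infty$, and $(\ast)$ gives (i).

For (iii), Lemma 3.3 and (2.4) provide the energy bounds needed in Theorem 2, locally uniformly. So $\kappa_k^2\mathcal L^{n+1}\llcorner E_k$ is locally bounded, and every weak limit $\sigma$ satisfies $\sigma(B_r(x))\le Cr^{n-1}$ locally. Thus $\sigma\ll\mathcal H^{n-1}$ and $\sigma(S_*)=0$.

By Lemma 3.3, $\sigma$ is concentrated on the $C^1$ manifold $S_Y$. Theorem 1(iii), applied at smaller and smaller scales with $\delta\to0$, shows that its density there is $a$. This proves (iii). In particular,
$$\liminf_k\kappa_k^2v_k\ge a\,\mathcal H^{n-1}(S_Y)>0,\qquad\text{so}\qquad1/\kappa_k\le C\sqrt{v_k}.$$

For (ii), by (i) the sets $Z_k\cap A$ accumulate only at the finitely many tetrahedral points in $A$. Suppose $x_k,x_k'\in Z_k$ converge to the same such point, with $\kappa_k|x_k-x_k'|\to\infty$. Rescale around $x_k$ by $|x_k-x_k'|$.

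By (2.4), a subsequence converges to an entire dry minimizer whose density at infinity is at most that of the tetrahedral cone. By $(\ast)$, it has two distinct tetrahedral points. Monotonicity makes it a tetrahedral cone about each of them, which is impossible.

So the part of $Z_k\cap A$ near each tetrahedral point has diameter at most $C/\kappa_k\le C\sqrt{v_k}$. ∎
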